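\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\def\Pb{\mathbf{P}}
\def\Eb{\mathbf{E}}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\newcommand{\pat}[1]{\langle #1\rangle}

\title{An explicit step towards the $\frac13$--$\frac23$ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite poset which is not a chain has two elements whose two
relative orders each occur in more than $29\%$ of the linear extensions. The best
previous bound, due to Aires, Chan, Pak and Panova, exceeds
$\frac{5-\sqrt5}{10}\approx0.2764$ by a tiny unspecified amount.
The conjectured bound $\frac13$ remains open.
\end{abstract}

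\maketitle

\section{Introduction}

The main obstacle to finding a balanced pair in a poset has long been the Fibonacci
poset, whose well balanced pairs all sit near its ends. In this paper we do not
look for a balanced pair in the parts of a poset that resemble it. We show instead
that a badly balanced poset must split into two chains from bottom to top, and for
such posets the answer is known.

\subsection{Background}
Let $P=(X,\prec)$ be a finite poset on $n$ elements, and let
$f:X\to\{1,\dots,n\}$ be a uniformly random \emph{linear extension}, that is, an
order preserving bijection. The \emph{balance constant} of $P$ is
\[
\delta(P):=\max_{x\ne y}\ \min\bigl\{\Pb[f(x)<f(y)],\ \Pb[f(y)<f(x)]\bigr\}.
\]

\begin{conj}[The $\frac13$--$\frac23$ conjecture \cite{Kis68,Fre75,Lin84}]\label{conj}
If $P$ is not a chain, then $\delta(P)\ge\frac13$.
\end{conj}

Linial \cite{Lin84} proved this for posets of width two. It also holds for
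semiorders \cite{Bri89}, for $6$-thin posets \cite{Pec08}, and for $n\le14$
\cite{Gup26}; see \cite{CP25} for a survey. Aires \cite{Air26}, building on
\cite{AK25a}, recently showed that $\delta(P)\to\frac12$ as the width grows.

For general posets, Kahn and Saks \cite{KS84} obtained $\delta(P)\ge\frac3{11}$.
Brightwell, Felsner and Trotter \cite{BFT95} raised this to
$\frac{5-\sqrt5}{10}$, which is the balance constant of the infinite Fibonacci
poset \cite{Bri88}, given by $x_i\prec x_j$ for $j\ge i+2$.
Aires, Chan, Pak and Panova \cite{ACPP26} were the first to pass this value: they
proved that $\delta(P)\ge\frac{5-\sqrt5}{10}+\varepsilon$ for some $\varepsilon>0$.
Their $\varepsilon$ is extremely small and is not computed, and they suggest an
explicit gain of $0.001$ as a next goal \cite[\S7.4]{ACPP26}.

\subsection{Main result}

\begin{thm}[Main theorem]\label{thm:main}
Every finite poset $P$ that is not a chain has elements $x,y$ with
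\[
0.29\ <\ \Pb[f(x)<f(y)]\ <\ 0.71.
\]
\end{thm}

Thus one can take $\varepsilon=0.0136$, which is just under a quarter of the
distance to $\frac13$. This falls short of Conjecture~\ref{conj}, and
\S\ref{ss:barrier} describes an obstacle to going all the way. The proof uses
neither the results on large width and large range needed in \cite{ACPP26}
nor a computer search.

\subsection{Runs and breaks}
Suppose that $\delta(P)\le0.29$. The majority relation then orders $X$ linearly.
Let $h(x):=\Eb[f(x)]$. Following \cite{BFT95}, we consider three consecutive
elements $(x,y,z)$ and their \emph{surplus} $h(z)-h(x)-2$. In the language of
\cite{ACPP26}, this is a difference of two displacements. Both papers select one
triple of nonpositive surplus. We use all triples at once.

Call a triple \emph{regular} if $x\prec z$, and a \emph{break} otherwise.
A regular triple can have negative surplus. However, a run of consecutive regular
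triples consists of two chains, and its total surplus is bounded below by two terms
attached to its ends. The following inequality bounds these terms independently
of the length of the run.

\begin{thm}[Two-chain inequality]\label{thm:TP}
Let $a,a',b,b'$ be distinct elements of a finite poset, with $a\prec a'$ and
$b\prec b'$. Then
\[
\Pb[f(b')<f(a)]\cdot\Pb[f(b)<f(a')]\ \le\ \Pb[f(b)<f(a)]\cdot\Pb[f(b')<f(a')].
\]
\end{thm}

We have not seen this stated, but it follows quickly from the inequalities of
Fishburn and Ahlswede--Daykin, in the spirit of \cite{She82,BFT95}. Other recent
applications of Fishburn's inequality to initial segments of linear extensions
appear in \cite{Haq26,Vir26}.

We charge each end of a run to the adjacent break, and prove that every break
retains a positive amount. Since the surpluses add up to zero, there are no
breaks, and Linial's theorem gives a contradiction.

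\subsection{Paper structure}
Section~\ref{s:prelim} collects estimates for a single pair of elements, and
Section~\ref{s:TP} proves Theorem~\ref{thm:TP}. In Section~\ref{s:runs} we analyze
runs and reduce Theorem~\ref{thm:main} to two propositions on breaks. These are
proved in Sections~\ref{s:C} and~\ref{s:B}. Section~\ref{s:fin} contains final remarks.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
Throughout the paper,
\[
\theta:=0.29,\qquad r:=\frac{\theta}{1-\theta}=\frac{29}{71}.
\]
We write $x\parallel y$ for incomparable elements. We abbreviate the event
$f(x)<f(y)$ to $x<y$, and the words ``before'', ``after'' and ``between'' refer
to $f$. The \emph{pattern} $\pat{w_1\cdots w_l}$ is the event that
$w_1,\dots,w_l$ occupy consecutive positions in this order.
All injections between sets of linear extensions below are obtained by swapping
adjacent incomparable elements.

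\subsection{The Kahn--Saks estimates}
For an ordered pair $(x,y)$ with $x\parallel y$, and for $i\ge1$, let
\begin{gather*}
a_i:=\Pb[f(y)-f(x)=i],\qquad b_i:=\Pb[f(x)-f(y)=i],\\
p:=\Pb[y<x],\qquad u:=b_1/p\in(0,1],\qquad g:=h(y)-h(x).
\end{gather*}

\begin{lemma}[{\cite{KS84}; see also \cite[\S2]{BFT95}}]\label{lem:KS}
We have $a_1=b_1>0$, $\,a_2+b_2\le2b_1$, and $a_i\le a_{i-1}+a_{i+1}$ for $i\ge2$.
Both sequences $(a_i)$ and $(b_i)$ are log-concave without internal zeros.
\end{lemma}

The next lemma is a form of the packing argument of \cite{KS84,BFT95}.

\begin{lemma}\label{lem:pack}
For all integers $j\ge0$ and $\ell\ge2$,
\begin{gather}
\sum_{i>j}b_i\le p(1-u)^j,\qquad \sum_i i\,b_i\le\frac pu,\qquad
b_2\ge pu(1-u),\label{eq:tail}\\
g\ \ge\ \ell-p\,\frac{(1+u)^\ell}{u},\label{eq:int}\\
g\ \ge\ \ell+\frac12-p\,(1+u)^{\ell-2}\,\frac{4u^2+5u+2}{2u}.\label{eq:half}
\end{gather}
\end{lemma}

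\begin{proof}
By log-concavity, the ratio $b_i/\sum_{l\ge i}b_l$ is nondecreasing on the support,
so it is at least $u$. This gives the first bound, and summing over $j$ gives the
second. Summing $b_{i+1}\le(b_2/b_1)b_i$ gives the third. Hence
$a_2\le(1+u)a_1$, and so $a_i\le pu(1+u)^{i-1}$ for all $i$.
For every real $c$,
\begin{equation}\label{eq:level}
g=c(1-p)+\sum_i(i-c)a_i-\sum_i i\,b_i.
\end{equation}
For \eqref{eq:int}, take $c=\ell$, discard the terms of the first sum with
$i\ge\ell$, and insert the bounds above. For \eqref{eq:half}, take
$c=\ell+\frac12$, discard the terms with $i>\ell+1$, and use also
$a_{\ell+1}-a_\ell\ge-a_{\ell-1}$.
\end{proof}

Let $H(u)$ be the largest of the right sides of \eqref{eq:int} and \eqref{eq:half}
over $\ell\ge2$, evaluated at $p=\theta$. Each coefficient of $-p$ is at least $4$, so
\begin{equation}\label{eq:H}
g\ \ge\ H(u)+4(\theta-p)\qquad\text{whenever }p\le\theta.
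\end{equation}
For $p\le\theta$, take $\ell=\lceil\xi\rceil$ in \eqref{eq:int}, where
$\xi=\ln(1/p)/\ln(1+u)$. Since $(1+u)^{\ell-\xi}\le1+(\ell-\xi)u$, we get
\begin{equation}\label{eq:log}
g\ \ge\ \frac{\ln(1/p)}{\ln(1+u)}-\frac1u.
\end{equation}
The function $1/\ln(1+u)-1/u$ is decreasing and exceeds $0.48$ at $u=0.26$.
Taking $p=\theta$ in the same computation therefore gives
\begin{equation}\label{eq:small}
H(u)\ \ge\ \frac{\ln(1/\theta)}{\ln(1+u)}-\frac1u\ \ge\ \frac{0.2378}{u}+0.594
\qquad(0<u\le0.26).
\end{equation}

For larger $u$ we use \eqref{eq:int} with $\ell=5$ on $[0.26,0.36]$ and with
$\ell=4$ on $[0.36,0.5]$, and \eqref{eq:half} with $\ell=3$ on $[0.5,0.65]$ and with
$\ell=2$ on $[0.65,1]$. These four functions of $u$ are concave. Evaluating them
shows that $H$ lies above the piecewise linear interpolation of the following values:
\begin{equation}\label{eq:Htable}
\begin{array}{c|cccccccc}
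u&0.26&0.36&0.39&0.44&0.5&0.65&0.85&1\\\hline
H\ge&1.457&1.244&1.224&1.166&1.063&0.945&0.940&0.905
\end{array}
\end{equation}
In particular, $H(u)\ge0.905$ for all $u\in(0,1]$.

\begin{lemma}[Short reversals]\label{lem:short}
If $p\le\theta$ and $g\ge2$, then for every $k\ge0$,
\[
b_1+\dots+b_k\ \ge\ 0.04\min\{k,3\}-\frac{g-2}{16}.
\]
\end{lemma}

\begin{proof}
Let $\omega:=1-(1-u)^3$. By \eqref{eq:tail} and concavity in $k$, the left side is
at least $p\,\omega\min\{k,3\}/3$. So it suffices to show that $g+16p\omega\ge3.92$.

Let $u\ge0.26$. By \eqref{eq:int}, we have $g+16p\omega\ge4-p\chi(u)$, where
$\chi(u):=(1+u)^4/u-16\omega$. This function is convex, with $\chi(0.26)<0.18$
and $\chi(1)=0$, and the claim follows.

Let $u\le0.26$. Add $16p\omega$ to the right side of \eqref{eq:log}. The result
decreases in $p\in(0,\theta]$, since its derivative is at most
$48u-1/(\theta u)<0$. Putting $p=\theta$, and using \eqref{eq:small} and
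$\omega\ge3u(1-u)$, we obtain
\[
g+16p\omega\ \ge\ 0.594+\frac{0.2378}{u}+13.92\,u(1-u).
\]
The minimum of the right side on $(0,0.26]$ is attained near $u=0.158$ and
exceeds $3.94$.
\end{proof}

\section{Proof of Theorem~\ref{thm:TP}}\label{s:TP}

For $S\subseteq X$, let $e(S)$ be the number of linear extensions of the subposet
induced on $S$. Fishburn's inequality \cite{Fis84} (see \cite[Thm~7.4]{CP25})
implies that
\begin{equation}\label{eq:Fish}
e(I)\,e(J)\ \le\ e(I\cup J)\,e(I\cap J)
\end{equation}
when $I,J$ are both order ideals, or both complements of order ideals.
The Ahlswede--Daykin inequality \cite{AD78} says that if nonnegative functions on a
finite distributive lattice satisfy
$F_1(I)F_2(J)\le F_3(I\vee J)F_4(I\wedge J)$ for all $I,J$, then
$\sum F_1\cdot\sum F_2\le\sum F_3\cdot\sum F_4$.

For an ideal $I$ and an element $v$, let $\pi_v(I)$ be the probability that $I$ is
the set of elements before $v$. It equals $e(I)\,e(X\setminus(I+v))/e(X)$ if
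$v\notin I$ and $I+v:=I\cup\{v\}$ is an ideal, and zero otherwise. On the lattice
of ideals, define
\[
F_1(I):=\pi_{b'}(I)\mathbf 1_{a\notin I},\quad
F_2(I):=\pi_{b}(I)\mathbf 1_{a'\notin I},\quad
F_3(I):=\pi_{b'}(I)\mathbf 1_{a'\notin I},\quad
F_4(I):=\pi_{b}(I)\mathbf 1_{a\notin I}.
\]
Their sums are the four probabilities in the theorem.
Suppose that $F_1(I)F_2(J)>0$. From $a\prec a'$ we get $a'\notin I$, and from
$b\prec b'$ we get $b\in I$ and $b'\notin J$. Therefore
\[
(I+b')\cup(J+b)=(I\cup J)+b',\qquad (I+b')\cap(J+b)=(I\cap J)+b.
\]
Apply \eqref{eq:Fish} to $I,J$, and to the complements of $I+b'$, $J+b$. The
product of the two inequalities is $F_1(I)F_2(J)\le F_3(I\cup J)F_4(I\cap J)$,
and the theorem follows. \qed

\section{Runs and the proof of Theorem~\ref{thm:main}}\label{s:runs}

\subsection{Setup}
From here to the end of Section~\ref{s:B}, assume that $P$ is not a chain and
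$\delta(P)\le\theta$. Adjoin a two-element chain below $P$ and another above it.
This changes neither $\delta(P)$ nor the width.

As $3(1-\theta)>2$, the relation $\Pb[x<y]\ge1-\theta$ is a tournament without
$3$-cycles, as in \cite{Bri89}. Hence we can list $X=\{v_1,\dots,v_n\}$ so that
\begin{equation}\label{eq:order}
\Pb[v_j<v_i]\le\theta\qquad\text{for all }i<j.
\end{equation}
This list extends $\prec$. By \emph{duality} we mean reversing $\prec$, the list,
and all linear extensions.

A \emph{triple} is $T=(v_{i-1},v_i,v_{i+1})$, and its \emph{surplus} is
$s(T):=h(v_{i+1})-h(v_{i-1})-2$. The positions of $v_1,v_2,v_{n-1},v_n$ are fixed,
so telescoping gives
\begin{equation}\label{eq:zero}
\sum_T s(T)=0.
\end{equation}
A \emph{run} is a maximal block of $m\ge1$ consecutive regular triples. Write its
$m+2$ elements in the order of the list as $y_0,z_0,y_1,z_1,\dots$ They form two chains
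\[
Y:\ y_0\prec\dots\prec y_j,\qquad Z:\ z_0\prec\dots\prec z_k,
\qquad\text{where }j=\lceil m/2\rceil,\ k=\lfloor m/2\rfloor.
\]
All other elements of $X$ are \emph{outside} the run. Let $K$ be the number of
elements of the run strictly between $y_0$ and $z_0$, whichever comes first. Then
\begin{equation}\label{eq:K}
\Eb K=\sum_{i=1}^j\Pb[y_i<z_0]+\sum_{i=1}^k\Pb[z_i<y_0].
\end{equation}

\begin{lemma}[Geometric decay]\label{lem:decay}
We have $\Pb[y_i<z_0]\le\theta r^{i-1}$ for $1\le i\le j$, and
$\Pb[z_{i+1}<y_0]\le r\,\Pb[z_i<y_0]$ for $0\le i<k$.
\end{lemma}

\begin{proof}
By \eqref{eq:order}, $\Pb[y_1<z_0]\le\theta$. For $1\le i<j$,
Theorem~\ref{thm:TP} applied to $z_0\prec z_i$ and $y_i\prec y_{i+1}$ gives
\[
\Pb[y_{i+1}<z_0]\ \le\ \Pb[y_i<z_0]\,\frac{\Pb[y_{i+1}<z_i]}{\Pb[y_i<z_i]}
\ \le\ r\,\Pb[y_i<z_0].
\]
For the second claim, use $y_0\prec y_{i+1}$ and $z_i\prec z_{i+1}$ in the same way.
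\end{proof}

\subsection{The charge of a break}
Let $T=(x,y,z)$ be a break. Suppose that the next triple is regular, so that a run
starts with $y_0=y$ and $z_0=z$. Define
\begin{align*}
\alpha&:=\Pb[0<f(x)-f(y)\le j],\qquad\quad \beta:=\Pb[0<f(x)-f(z)\le k],\\
N&:=\Pb[\,y<z<y_1,\text{ and some element other than $x$ is between $y$ and $z$}\,],
\end{align*}
and put
\[
\Gamma^+(T):=\alpha+\beta+N-\Eb K.
\]
If the next triple is a break, put $\Gamma^+(T):=0$. Define $\Gamma^-(T)$ dually,
using the preceding run. The \emph{charge} of $T$ is $s(T)+\Gamma^+(T)+\Gamma^-(T)$.

\begin{lemma}[Discharging]\label{lem:charge}
The sum of the charges of all breaks is at most zero.
\end{lemma}

\begin{proof}
Fix a run, and let $K^*$ be the number of its elements between its last two
elements. An \emph{incidence} is a pair $(e,C)$, where $C\in\{Y,Z\}$ and $e$ is an
outside element lying between the bottom and the top of $C$. Let $I$ be the number
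of incidences. We claim that
\begin{equation}\label{eq:run}
f(y_j)-f(y_0)+f(z_k)-f(z_0)-2m\ =\ I-K-K^*.
\end{equation}
Indeed, the two differences count the $m$ steps along the chains, the incidences,
and those elements of the run which lie between the ends of the other chain.
Of the $m+2$ elements, $1+K$ come before the bottom of the other chain and
$1+K^*$ come after its top. This proves \eqref{eq:run}. The expectation of its left
side is the total surplus of the run.

Suppose that the run is preceded by a break $(x,y,z)$. The events defining $\alpha$
and $\beta$ give the incidences $(x,Y)$ and $(x,Z)$, since $f(y_j)\ge f(y)+j$ and
$f(z_k)\ge f(z)+k$. On the event defining $N$, choose an element $e\ne x$ between
$y$ and $z$. It comes before $z_0$ and $y_1$, so it is outside the run and $(e,Y)$
is an incidence. Dually, a break following the run supplies incidences involving
its last element $x^*$ and an element $e^*\ne x^*$.

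No incidence is counted at both ends. First, $e\ne e^*$, because $e$ comes before
all elements of the run except $y_0$, while $e^*$ comes after the penultimate one.
Next, if $e=x^*$, then $z_0,y_1,\dots,y_{j-1}$ lie between $x^*$ and $y_j$. So
$f(y_j)-f(x^*)>j$, and the far end does not count $(x^*,Y)$. The case $e^*=x$ is dual.

Finally, the first triple is regular and the first run has $K=0$. Dually, the last
run has $K^*=0$. Thus the total surplus of every run is at least $\Gamma^+$ of the
preceding break plus $\Gamma^-$ of the following break, where a missing break
contributes zero. Now apply \eqref{eq:zero}.
\end{proof}

\subsection{Completion of the proof}
A break $(x,y,z)$ has $x\parallel z$. Up to duality, it is of one of the two types
below, which are Cases~C and~B of \cite{BFT95}.

\begin{prop}[Antichain breaks]\label{prop:C}
If $x,y,z$ are pairwise incomparable, then the break $(x,y,z)$ has positive charge.
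\end{prop}

\begin{prop}[Mixed breaks]\label{prop:B}
If $y\prec z$, $x\parallel y$ and $x\parallel z$, then the break $(x,y,z)$ has
positive charge.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:charge} and the two propositions, there are no breaks. So
$v_i\prec v_{i+2}$ for all $i$, and $P$ has width two. Then $\delta(P)\ge\frac13$
by \cite{Lin84}, contrary to the assumption $\delta(P)\le\theta$.
\end{proof}

\section{Proof of Proposition~\ref{prop:C}}\label{s:C}

Let $(x,y,z)$ be an antichain break with surplus $s$. The symbols $a_i,b_i,p,u,g$
refer to the pair $(x,y)$, and $p',u',g'$ refer to $(y,z)$. Thus $s=g+g'-2$ and
$p,p'\le\theta$. Duality exchanges primed and unprimed quantities.

\subsection{A lower bound for the surplus}
The estimate \eqref{eq:H} treats the two pairs separately. The next lemma couples
them. Let
\[
\Phi(u):=3+3u+\frac1u+\frac{(1-u)^3}{4},\qquad
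\mu:=\max\Bigl\{0,\ p\,\frac{7u-5}{2}-\frac{p'(1-u')}{2}\Bigr\},
\]
and define $\mu'$ dually.

\begin{lemma}\label{lem:anti}
We have $g+g'\ \ge\ 6-p\,\Phi(u)-p'\,\Phi(u')+\mu+\mu'$.
\end{lemma}

\begin{proof}
Let $U:=f(y)-f(x)$ and $V:=f(z)-f(y)$. By \eqref{eq:level} with $c=3$ and
\eqref{eq:tail},
\begin{equation}\label{eq:three}
g\ \ge\ 3-p\Bigl(3+3u+\frac1u\Bigr)-(a_2-a_1)+\Eb(U-3)_+ .
\end{equation}

\smallskip\noindent\emph{Step 1: bounding $a_2-a_1$.}
Write an extension with the pattern $\pat{xy}$ as
$\cdots c_2\,c_1\,x\,y\,e_1\,e_2\cdots$. Call it \emph{open} if $c_1\parallel x$,
and \emph{special} if $x\prec e_1$ and $y\parallel e_1$.
A pattern $\pat{x\,e\,y}$ can be turned into the open $\pat{e\,x\,y}$ if
$e\parallel x$, and into the special $\pat{x\,y\,e}$ if $x\prec e$. Hence
$a_2\le\Pb[\text{open}]+\Pb[\text{special}]$, which means that
\[
a_2-a_1\ \le\ \Pb[\text{open and special}]-\Pb[\pat{xy},\text{ neither open nor special}].
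\]
In an open and special extension, $c_2$ and $e_2$ exist, because of the adjoined
chains. We split these extensions into five classes.
\begin{enumerate}
\item If $e_2\parallel y$, rearrange to $\pat{x\,c_1e_1e_2\,y}$.
\item If $y\prec e_2$ and $c_2\parallel x$, rearrange to $\pat{x\,c_2c_1e_1\,y}$.
\end{enumerate}
In both cases $U=4$. The element in the center of the pattern is above $x$ in (1)
and not in (2), so the images are disjoint. Let $\cA$ be their union.
In the other classes $c_2\prec x$ and $y\prec e_2$, so $z\notin\{c_2,e_1,e_2\}$.
\begin{enumerate}\setcounter{enumi}{2}
\item If $z=c_1$, rearrange to $\pat{c_2\,x\,y\,z}$, which is neither open nor special.
\item If $z$ is after $e_2$, rearrange to $\pat{y\,x\,e_1e_2}$. Then $V\ge4$.
Let $\cB$ be the image.
\item If $z$ is before $c_2$, consider the four arrangements
\[
\pat{c_1\,x\,y\,e_1},\quad \pat{x\,c_1\,y\,e_1},\quad
\pat{c_1\,x\,e_1\,y},\quad \pat{x\,c_1e_1\,y}.
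\]
They have $U=1,2,2,3$, and the middle two differ in whether the element after $x$
is above $x$. So they define four injections into $\{V\le-4\}$ with disjoint images.
By \eqref{eq:tail}, this class has probability at most $p'(1-u')^3/4$.
\end{enumerate}
Altogether,
\begin{equation}\label{eq:a2}
a_2-a_1\ \le\ \Pb[\cA]+\Pb[\cB]+\frac{p'(1-u')^3}{4}.
\end{equation}

\smallskip\noindent\emph{Step 2: adding the two sides.}
Let $\cA'\subseteq\{V=4\}$ and $\cB'\subseteq\{U\ge4\}$ be the dual sets.
The members of $\cA'$ have a pattern $\pat{y\,e_2e_1c_1\,z}$ or
$\pat{y\,e_1c_1c_2\,z}$ with $e_1\prec z$ and $c_1\parallel z$. In $\cB$, neither
of the two elements following $y$ is below $z$. Thus $\cA'\cap\cB=\varnothing$, and
\begin{equation}\label{eq:lambda}
\lambda:=\Eb(V-3)_+-\Pb[\cA']-\Pb[\cB]\ \ge\
\Pb[V\ge5]+\Pb[V=4,\ f\notin\cA'\cup\cB].
\end{equation}
Adding \eqref{eq:three} to its dual, and using \eqref{eq:a2} and its dual, we get
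\[
g+g'\ \ge\ 6-p\,\Phi(u)-p'\,\Phi(u')+\lambda+\lambda'.
\]
By duality, it remains to show that $\lambda\ge\mu$. Clearly $\lambda\ge0$.

\smallskip\noindent\emph{Step 3: bounding $\lambda$.}
Let $t:=\Pb\pat{xyz}$, which is the same for all six orders of $x,y,z$. Let
\begin{align*}
D&:=\Pb[\pat{yx},\ V\le-2],\\
\nu&:=\Pb[\pat{y\,x\,z\,e}\text{ for some $e$ with }x\prec e,\ e\parallel y,\ e\parallel z],\\
\nu'&:=\Pb[\pat{y\,x\,e\,z}\text{ for some }e\prec z].
\end{align*}
Sort the extensions with the pattern $\pat{yx}$ by the value of $V$.
Those with $V<0$ have probability $t+D$, and those with $V=2$ have probability $t$.
Those with $V=3$ have probability at most $t+\nu'$, since $\pat{y\,x\,e\,z}$ with
$e\parallel z$ can be turned into $\pat{y\,x\,z\,e}$.
Those in $\cB$ with $V=4$ have probability at most $\nu$: move $z$ two places to
the left. Those in $\cA'$ have the form $\pat{y\,x\,e_1c_1\,z}$ with $e_1\prec z$,
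and so have probability at most $\nu'$: swap $c_1$ and $z$.
The remaining ones are counted in \eqref{eq:lambda}. Therefore
\begin{equation}\label{eq:b1}
pu=b_1\ \le\ 3t+2\nu'+\nu+D+\lambda.
\end{equation}
The event $U\le-2$ contains $\pat{yzx}$, and also the rearrangements
$\pat{y\,e\,x\,z}$ and $\pat{y\,e\,z\,x}$ of the extensions counted by $\nu'$.
The event $V\le-2$ contains $\pat{zxy}$, the extensions counted by $D$, their images
under swapping $x$ and $y$, and the rearrangements $\pat{x\,z\,e\,y}$ and
$\pat{z\,x\,e\,y}$ of the extensions counted by $\nu$. In each list the sets are
disjoint, so
\[
t+2\nu'\le p(1-u),\qquad t+2D+2\nu\le p'(1-u').
\]
Together with \eqref{eq:b1}, this gives
$pu\le\frac52p(1-u)+\frac12p'(1-u')+\lambda$, as required.
\end{proof}

\subsection{The cost of an adjacent run}
Let $(\gamma_1,\dots,\gamma_5):=(0.16,\ 0.247,\ 0.296,\ 0.303,\ 0.323)$, and define
\[
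\kappa(u):=\max_{1\le j\le5}\ \bigl\{\gamma_j-\theta+\theta(1-u)^j\bigr\}.
\]
The function $\kappa$ is convex on $[0,1]$, and $0<\kappa\le0.323$.

\begin{lemma}\label{lem:cost}
If $s\ge0$, then $\Gamma^+\ \ge\ -\kappa(u)-(\theta-p)-s/16$.
\end{lemma}

\begin{proof}
We may assume that a run follows the break, since otherwise $\Gamma^+=0$.
Let $\eta:=\Pb[z_1<y]$, with $\eta:=0$ if $k=0$. The events $\pat{zy}$, $\pat{zxy}$
and $z_1<y$ are disjoint, and each implies $z<y$. Hence
$\Pb\pat{yz}+\Pb\pat{yxz}\le\theta-\eta$. By \eqref{eq:order},
\[
N\ =\ \Pb[y<z<y_1]-\Pb\pat{yz}-\Pb\pat{yxz}+\Pb[\text{$E$}]\ \ge\ 1-3\theta+\eta\ =\ 0.13+\eta,
\]
where $E$ is the event that $\pat{yz}$ or $\pat{yxz}$ holds but $y<z<y_1$ fails
(in fact $E$ is empty). Lemma~\ref{lem:short} for the pair $(x,z)$ gives
$\beta\ge0.04\min\{k,3\}-s/16$. The term $\eta$ cancels the first term of the second
sum in \eqref{eq:K}, so Lemma~\ref{lem:decay} yields
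\[
\Eb K-N-\beta-\frac s{16}\ \le\
\theta\sum_{i=0}^{j-1}r^i+\theta\sum_{i=2}^{k}r^i-0.13-0.04\min\{k,3\}.
\]
Here $k\in\{j-1,j\}$. For $j=1,2,3,4$, the right side is largest at $k=0,2,2,4$
respectively, and is at most $\gamma_j$. For $j\ge5$ it is less than
$\theta(1+r^2)/(1-r)-0.25<\gamma_5$. Finally, by \eqref{eq:tail},
\[
\alpha\ \ge\ p\bigl(1-(1-u)^j\bigr)\ \ge\ \theta-\theta(1-u)^{\min\{j,5\}}-(\theta-p).
\qedhere
\]
\end{proof}

\subsection{Putting the bounds together}
By Lemma~\ref{lem:cost} and its dual, the charge is positive provided that
\begin{equation}\label{eq:goal}
s\ >\ \tfrac87\bigl(\kappa(u)+\kappa(u')+2\theta-p-p'\bigr).
\end{equation}
Note that \eqref{eq:goal} itself implies $s>0$. Define
\begin{gather*}
\Psi(u):=3-\theta\,\Phi(u),\qquad
M(u):=\max\bigl\{0,\ \theta(7u-5)/2-0.089\bigr\},\\
A(u):=H(u)-1-\tfrac87\kappa(u),\qquad B(u):=\Psi(u)+M(u)-1-\tfrac87\kappa(u).
\end{gather*}
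By \eqref{eq:H}, inequality \eqref{eq:goal} holds if $A(u)+A(u')>0$.

It also holds if $u,u'\ge0.39$ and $B(u)+B(u')>0$. Indeed, in this range
$p'(1-u')/2\le0.089$, so $\mu\ge M(u)-(\theta-p)$. Since $\Phi\ge6$, we get
\[
3-p\,\Phi(u)+\mu\ \ge\ \Psi(u)+M(u)+5(\theta-p).
\]
The same holds for the primed quantities, and Lemma~\ref{lem:anti} applies.

Direct evaluation gives
\[
\begin{array}{c|cccccccc}
u&0.26&0.36&0.39&0.44&0.5&0.65&0.85&1\\\hline
\frac87\kappa\le&0.142&0.094&0.083&0.066&0.049&0.040&0.038&0.038\\
\Psi\ge&&&1.030&1.075&1.105&1.115&1.049&0.970
\end{array}
\]
Since $\Psi$ and $-\kappa$ are concave, these bounds can be interpolated linearly,
as in \eqref{eq:Htable}. The function $M$ is linear on $[0.85,1]$, with
$M(0.85)>0.048$ and $M(1)=0.201$. For $u\le0.26$, inequality \eqref{eq:small} gives
$A(u)\ge1.508-1-0.370$. We arrive at the following lower bounds:
\[
\begin{array}{c|cccc}
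u\in&(0,0.39]&[0.39,0.44]&[0.44,0.85]&[0.85,1]\\\hline
A\ge&0.138&0.100&-0.098&-0.133\\
B\ge&&-0.053&0.009&0.059
\end{array}
\]
By duality, assume that $u\le u'$. If $u\le0.39$, or if $u\le0.44$ and $u'\le0.85$,
then $A(u)+A(u')>0$. In all other cases $B(u)+B(u')>0$. This proves
\eqref{eq:goal} and the proposition. \qed

\section{Proof of Proposition~\ref{prop:B}}\label{s:B}

Let $y\prec z$, $x\parallel y$ and $x\parallel z$. The symbols $b_i,p,u,g$ refer to
the pair $(x,y)$. Put $g':=h(z)-h(y)$ and
\[
R:=p-b_1=p(1-u),\qquad t:=\Pb\pat{xyz}=\Pb\pat{yxz}=\Pb\pat{yzx}.
\]
Note that $t\le b_1$ and $t\le b_2\le R$. The charge is the sum of
$g'-1+\Gamma^+$ and $g-1+\Gamma^-$, which we estimate in turn.

\begin{lemma}\label{lem:right}
We have $g'-1+\Gamma^+\ \ge\ \max\bigl\{b_1,\ 3b_1+\frac12b_2-\frac52t-0.06\bigr\}$.
\end{lemma}

\begin{proof}
The number $g'-1$ is the expected number of elements between $y$ and $z$. The element
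$x$ is one of them whenever $f(x)-f(y)\in\{1,2\}$, except on $\pat{yzx}$. So
\[
\Pb[y<x<z]\ \ge\ b_1+(b_2-t)\ \ge\ b_1+\tfrac12(b_2-t).
\]
The elements $x,y$ are adjacent with probability $2b_1$, and they are adjacent and
immediately followed by $z$ with probability $2t$. If no run follows the break, we
therefore have $g'-1\ge\Pb[y<x<z]+2(b_1-t)$, which suffices.

Suppose that a run follows. Let $F$ be the event that $x,y$ are adjacent and some
outside element lies between this pair and $z$. The elements of the run between
$y$ and $z$ contribute $\Eb K$ to $g'-1$, and $\alpha\ge b_1$. Hence
\[
g'-1+\Gamma^+\ \ge\ \Pb[y<x<z]+\Pb[F]+b_1.
\]
If $x,y$ are adjacent and $F$ fails, then the elements between the pair and $z$ are
$y_1,\dots,y_i$ for some $i\ge0$. The case $i=0$ has probability $2t$. The case
$i=1$ has probability at most $2t$, by swapping $y_1$ and $z$. The case $i\ge2$ has
probability at most $\theta r<0.12$, by Lemma~\ref{lem:decay}. Thus
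$2\Pb[F]\ge\Pb[F]\ge2b_1-4t-0.12$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:left}
If the break is preceded by a run with one triple, then $\Gamma^-\ge0.13-b_1$.
In all other cases, $\Gamma^-\ \ge\ \frac52t-b_1-1.7R-0.071$.
\end{lemma}

\begin{proof}
If no run precedes the break, then $\Gamma^-=0$, and the claim follows from
$t\le b_1$ and $t\le R$. Otherwise the run ends with $x,y$. Write its chains from
the top as $y\succ y_1\succ\cdots$ and $x\succ x_1\succ\cdots$, and let $K,N,\beta$
denote the dual quantities defining $\Gamma^-$. Since $z$ always comes after $y$,
\[
N\ \ge\ \Pb[y_1<x<y]-\Pb\pat{xy}\ \ge\ 0.42-b_1.
\]
If the run has one triple, then $\Eb K=\Pb[x<y_1]\le\theta$, proving the first claim.

If the run is longer, then $\beta\ge\Pb\pat{zx}\ge t$. The event $y<x_1$ implies
$f(x)-f(y)\ge2$ and is disjoint from $\pat{yzx}$, so its probability is at most
$R-t$. By the duals of \eqref{eq:K} and Lemma~\ref{lem:decay},
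\[
\Eb K\ \le\ \frac{\theta+R-t}{1-r}\ \le\ 0.491+\frac{71}{42}(R-t).
\]
Substituting into $\Gamma^-\ge\beta+N-\Eb K$ proves the second claim.
\end{proof}

In the first case of Lemma~\ref{lem:left}, the charge is at least
$g-1+0.13$, which is positive since $g\ge0.905$. In the second case, by the two
lemmas and \eqref{eq:tail}, the charge is at least
\[
g-1.131+2b_1+\tfrac12b_2-1.7R\ \ge\ g-1.131+p\,\phi(u),
\]
where $\phi(u):=3.7u-1.7+\frac12u(1-u)\le2$. By \eqref{eq:H}, this is at least
\[
H(u)-1.131+\theta\,\phi(u)\ =\ H(u)-1.624+1.073\,u+0.145\,u(1-u).
\]
With the values in \eqref{eq:Htable}, this expression exceeds $0.01$ at all eight
points, the smallest value being at $u=0.5$. By concavity of $\phi$, it is positive on
$[0.26,1]$. For $u\le0.26$ it is positive as well, since \eqref{eq:small} gives
$H(u)+1.073\,u>1.78$. This proves the proposition. \qed

\section{Final remarks}\label{s:fin}

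\subsection{}
Finiteness is used in \eqref{eq:zero}, in treating the first and last runs, and in
Linial's theorem. The infinite Fibonacci poset has no breaks, which is why it does
not limit Propositions~\ref{prop:C} and~\ref{prop:B}.

\subsection{}\label{ss:barrier}
A different infinite poset does limit this approach. List its elements as
$\dots,x_0,y_0,x_1,y_1,\dots$, make each set $\{x_i,y_i,x_{i+1}\}$ an antichain, and
order all other pairs as listed. A linear extension of a finite section amounts to a
permutation of each of these triangles, such that no $x_i$ is moved in both of its
triangles. Let $\rho$ be the proportion of extensions of a section ending at $x_i$ in
which $x_i$ is last. Adding a triangle replaces $\rho$ by $(1+\rho)/(2+4\rho)$, so
$\rho\to(\sqrt{17}-1)/8$. Far from the ends, the worst balanced-looking pairs to
avoid are the consecutive ones: they have the largest reversal probability, which
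tends to
\[
\frac{\rho+2\rho^2}{1+2\rho+3\rho^2}=\frac{17+\sqrt{17}}{68}\approx0.3106.
\]
In the limit, every second triple is a break and all surpluses vanish. So one should
not expect to exclude breaks by local estimates beyond this value. A proof of
Conjecture~\ref{conj} along these lines would need a more general notion of a run.

\subsection{}
We do not claim that $0.29$ is the best constant that the method can give. The
estimates are weakest when a pair in a break has $u$ between $0.4$ and $0.5$, and
Lemma~\ref{lem:decay} is far from sharp for posets of width two. We have not been
able to close the gap between $0.29$ and $0.3106$.

\subsection*{Use of AI}
This paper was written by an AI model. The tabulated numbers are rounded values of
the elementary functions displayed in the text.

\end{document}
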